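\documentclass[a4paper]{amsart}

\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setenumerate[1]{leftmargin=*,labelindent=0pt,label=(\roman*)}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sym}{sym}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TT}{\mathrm{TT}}

\begin{document}

\title[Riemannian manifolds as vacuum Cauchy hypersurfaces]{Riemannian manifolds as Cauchy hypersurfaces of vacuum spacetimes}
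\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Riemannian manifold of dimension at least three with bounded scalar curvature, in particular every closed one, is isometric to a Cauchy hypersurface of a smooth vacuum spacetime. In contrast to earlier constructions, the embedding is global and the metric is prescribed exactly. The proof starts from the pure-trace second fundamental form of the lock principle and replaces its matter content by oscillations of the second fundamental form alone.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $(M^n,g)$ can be studied by regarding it as a spacelike hypersurface whose second fundamental form $k$ is at our disposal. A recent instance is the lock principle of Frenck--Hanke--Hirsch \cite{FHH}, where a piecewise constant multiple of $g$ makes mean-concave corners admissible for the spacetime positive mass theorem of \cite{KKL}; see \cite{AAQW} for an extension. The choice $k=cg$ raises the energy density by $\frac12n(n-1)c^2$, so that any metric with scalar curvature bounded below satisfies the dominant energy condition for large $c$. However, the resulting initial data contain matter. This leaves a basic question: which Riemannian manifolds are spacelike slices of \emph{vacuum} spacetimes?

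\medskip

The answers known to us are local or do not prescribe the metric. By the Campbell--Magaard theorem \cite{Campbell,Magaard}, a real analytic metric is locally induced on a hypersurface in a Ricci-flat space. For smooth metrics, R\'acz \cite{Racz} writes the constraint equations as a hyperbolic system for $k$, which gives solutions near an initial surface. Globally, every closed $3$-manifold carries some vacuum data \cite{Witt}, and the conformal method produces data in every conformal class \cite{Isenberg}, but it treats the conformal factor as an unknown.

\medskip

We show that the vacuum equations impose \emph{no} restriction on the geometry of a closed slice. This may be surprising, since for an asymptotically flat end the same equations force the metric to have non-negative ADM energy.

\medskip

Throughout, $(M,g)$ is a smooth Riemannian manifold without boundary. It need not be compact, complete or orientable. For symmetric $(0,2)$-tensors $k,\ell$ we put
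\[
\Pi(k):=(\tr k)g-k,\qquad Q(k,\ell):=\langle\Pi(k),\ell\rangle,\qquad \cJ k:=\dv k-d\tr k=-\dv\Pi(k),
\]
and $Q(k):=Q(k,k)=(\tr k)^2-|k|^2$. The vacuum constraint equations with cosmological constant $\Lambda$ read
\begin{equation}\label{eq:constraints}
Q(k)=2\Lambda-\scal_g,\qquad \cJ k=0 .
\end{equation}
By \cite{CBG}, every smooth solution $(g,k)$ is induced on a Cauchy hypersurface of a smooth globally hyperbolic spacetime $(\overline M,\overline g)$ with $\Ein_{\overline g}+\Lambda\overline g=0$. The main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$ with bounded scalar curvature, and let $\Lambda\in\bbR$. Then $(M,g)$ is isometric to a Cauchy hypersurface in a smooth $(n+1)$-dimensional spacetime satisfying $\Ein_{\overline g}+\Lambda\overline g=0$.

In particular, every closed Riemannian $3$-manifold is a Cauchy hypersurface in a Ricci-flat $4$-dimensional spacetime.
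\end{theorem}

This is the case $f=2\Lambda-\scal_g$, $k_0=0$ of the next statement.

\begin{theorem}\label{thm:constraints}
Let $n\ge3$, let $f$ be a bounded smooth function, let $k_0$ be a bounded smooth symmetric $(0,2)$-tensor on $(M^n,g)$, and let $\varepsilon>0$. For all sufficiently large $c$ there is a bounded smooth symmetric $(0,2)$-tensor $k$ with
\[
Q(k)=f,\qquad \cJ k=\cJ k_0,\qquad \Pi(k)>0,\qquad |\tr k-nc|\le\varepsilon c .
\]
\end{theorem}

On a closed manifold, the forms $\cJ k_0$ are exactly the $1$-forms which are $L^2$-orthogonal to the Killing fields. Hence the metric, the energy density and the momentum density can be prescribed independently, subject only to this necessary condition. We also obtain a global Campbell--Magaard theorem in Riemannian signature.

\begin{theorem}\label{thm:analytic}
Every closed real analytic Riemannian manifold of dimension at least $3$ is isometric to a hypersurface in a (not necessarily complete) Riemannian Einstein manifold. The Einstein constant can be prescribed.
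\end{theorem}

The proof has two steps. First, we add rapid oscillations to $cg$ which preserve the momentum constraint and use up almost all of the energy. This is convex integration in the style of Nash \cite{Nash}, Kuiper \cite{Kuiper} and Gromov \cite{Gromov}; see \cite{DS} for its use with divergence constraints. The main point is to keep $\Pi(k)$ uniformly positive definite, the ellipticity condition known from the thin sandwich problem \cite{BF}. Iterating this step would not give smooth solutions. Instead, we remove the remaining energy with one more wave, whose amplitude is coupled to a scalar unknown $u$. The Hamiltonian constraint then becomes an elliptic equation for $u$ with a maximum principle, which is solved without loss of derivatives, in the spirit of G\"unther \cite{Guenther}. The idea that high-frequency waves imitate matter goes back to Isaacson and Burnett \cite{Isaacson,Burnett}; see \cite{Touati} for the constraint equations. In those works the metric oscillates as well, whereas here it is fixed.

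\medskip

Section~\ref{sec:remarks} describes the limits of the result.

\section{Proof of the theorems}

Theorem~\ref{thm:constraints} follows by combining the approximate solution of Lemma~\ref{lem:approx} with the exact correction of Lemma~\ref{lem:exact}. Both use potentials for the equation $\cJ k=0$. We fix the H\"older exponent $\alpha:=1/8$.

\medskip

For a symmetric $(0,2)$-tensor $h$, let
\[
\cP h:=\Delta h+\nabla^2\tr h-2\sym\nabla\dv h+\tfrac1{n-1}(\dv\dv h-\Delta\tr h)\,g .
\]
Up to terms of order zero, this is $-2$ times the linearization of $A_g=\Ric_g-\frac{\scal_g}{2(n-1)}g$. The contracted Bianchi identity says that $\cJ_gA_g=0$ for every metric. Linearizing it shows that $\cJ\cP$ is a differential operator of \emph{first} order.

Let $p(\xi)$ be the endomorphism obtained from $\cP$ by replacing $\nabla$ with a covector $\xi\ne0$. Let $\TT_\xi$ be the space of trace-free symmetric tensors $e$ with $e(\xi,\cdot)=0$, and put $\hat g:=g/(n-2)$. Directly from the definitions,
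\begin{equation}\label{eq:symbol}
p(\xi)e=|\xi|^2e\quad(e\in\TT_\xi),\qquad p(\xi)\hat g=\xi\otimes\xi,\qquad \cP(u\hat g)=\nabla^2u .
\end{equation}

\begin{lemma}\label{lem:potential}
There are a locally finite cover of $M$ by relatively compact open sets $V_i$, $i\ge1$, and linear operators $\cK_i$ on symmetric $(0,2)$-tensors with the following properties.
\begin{enumerate}
\item $\cK_ih$ depends only on $h|_{V_i}$ and is supported in $\overline V_i$.
\item $\|\cK_ih\|_{C^{0,\alpha}}\le C_i\|h\|_{C^1(V_i)}$. If $h$ is of class $C^{j,\alpha}$ with $j\ge1$, then so is $\cK_ih$.
\item With $\cK:=\sum_i\cK_i$ and $\cT:=\cP+\cK$, we have $\cJ\cT h=0$ for all $h$ of class $C^2$, in the sense of distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the $V_i$ be smooth coordinate balls, let $\zeta_i\in C_c^\infty(V_i)$ be a partition of unity, and let $\zeta_i'\in C_c^\infty(V_i)$ equal $1$ near $\supp\zeta_i$. The $1$-form $\omega:=\cJ\cP(\zeta_ih)$ is of first order in $h$. It is orthogonal to the Killing fields of $V_i$, being the divergence of a compactly supported symmetric tensor. Solve the elliptic Dirichlet problem
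\[
\dv\cL_Zg=\omega\ \text{ on }V_i,\qquad Z=0\ \text{ on }\partial V_i .
\]
By the $L^p$-estimates, $\|Z\|_{C^{1,\alpha}}\le C\|\omega\|_{C^0}$. The remainder
\[
\omega':=\omega-\dv(\zeta_i'\cL_Zg)=-(\cL_Zg)(\nabla\zeta_i',\cdot)
\]
is supported away from $\supp\omega$. Hence it is smooth, and each of its $C^j$-norms is bounded by a multiple of $\|\omega\|_{C^0}$. It is also orthogonal to the Killing fields of $V_i$.

We now use the following result of \cite{CD,Delay}. A smooth $1$-form which is supported in a fixed compact subset of $V_i$ and orthogonal to the Killing fields of $V_i$ is the divergence of a smooth symmetric tensor supported in $\overline V_i$, and this tensor can be chosen to depend linearly and $C^\infty$-continuously on the form. Write $\omega'=\dv T$ in this way, and define $\cK_ih$ by $\Pi(\cK_ih)=\zeta_i'\cL_Zg+T$. Then $\cJ\cK_ih=-\cJ\cP(\zeta_ih)$, which gives (iii). The regularity statement in (ii) follows from the Schauder estimates for $Z$.
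\end{proof}

\begin{lemma}\label{lem:wave}
Let $\psi$ be a smooth function without critical points on an open set $U\subset M$. Let $F(x,\theta)\in\TT_{d\psi(x)}$ be smooth, $2\pi$-periodic with mean zero in $\theta$, and zero for $x$ outside a compact set $S\subset U$. For each $\eta>0$ there are $\lambda>0$ and a smooth symmetric tensor $w$ on $M$ such that
\[
\cJ w=0,\qquad |w(x)-F(x,\lambda\psi(x))|\le\eta\quad\text{for all }x\in M.
\]
The support of $w$ lies in the union of those $\overline V_i$ which meet $S$.
\end{lemma}

\begin{proof}
Let $G$ be the periodic solution of $\partial_\theta^2G=F$ with mean zero, and put $h:=\lambda^{-2}|d\psi|^{-2}G(x,\lambda\psi)$. By \eqref{eq:symbol}, $\cP h=F(x,\lambda\psi)+O(\lambda^{-1})$, and $\|h\|_{C^1}=O(\lambda^{-1})$. Take $w:=\cT h$ with $\lambda$ large.
\end{proof}

By the statement on supports, applying Lemma~\ref{lem:wave} along a locally finite family of sets $S$ produces locally finite sums.

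\begin{lemma}\label{lem:approx}
For each $\eta>0$ there is a smooth symmetric tensor $\sigma$ on $M$ with
\[
\cJ\sigma=0,\qquad |\tr\sigma|\le\eta,\qquad \big||\sigma|^2-1\big|\le\eta,\qquad \sigma\le\tfrac34g .
\]
\end{lemma}

\begin{proof}
In this proof $\delta>0$ is small, and the constants in $O(\cdot)$ depend only on $n$. Recall that every open cover of $M$ has a locally finite refinement by relatively compact open sets of multiplicity at most $n+1$.

\medskip

\emph{The case $n=3$.} Every $3$-manifold satisfies $w_2=w_1^2$. Hence $TM\otimes\det TM$ is orientable with vanishing second Stiefel--Whitney class, and therefore trivial. This yields an orthonormal coframe $(\vartheta^0,\vartheta^1,\vartheta^2)$ which is globally defined up to a common sign. The complex tensor
\[
\mathbf e:=\tfrac1{\sqrt2}(\vartheta^1-\mathrm i\vartheta^2)\otimes(\vartheta^1-\mathrm i\vartheta^2)
\]
is globally defined. For $z\in\mathbb C$ with $|z|=1$, the tensor $\operatorname{Re}(z\mathbf e)$ lies in $\TT_{\vartheta^0}$ and has eigenvalues $0,\pm1/\sqrt2$. It thus suffices to find a smooth $\sigma$ with $\cJ\sigma=0$ which is $O(\delta)$-close to $\operatorname{Re}(z\mathbf e)$ for some function $z$ of modulus one.

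The form $\vartheta^0$ need not be integrable, so we use local phases. Choose a cover $(U_j)_{j\ge1}$ as above, so fine that on $U_j$ there are a function $\psi_j$ without critical points and a smooth complex tensor $\mathbf e_j$ with real and imaginary parts in $\TT_{d\psi_j}$ and with $|\mathbf e_j-\mathbf e|\le\delta$. Let
\[
B(\rho):=\frac1{2\pi}\int_0^{2\pi}e^{\mathrm i\rho\sin\theta}\,d\theta
\]
be the Bessel function of order zero, which also governs Kuiper's corrugations, and let $\rho_*>0$ be one of its zeros. Choose real functions $\rho_j\in C_c^\infty(U_j)$ such that at every point of $M$ at least one of them equals $\rho_*$. Put $r_j:=\prod_{l>j}B(\rho_l)$ and $z_0:=1$. Then $r_0=0$ and $|r_j|\le1$.

Given a smooth function $z_{j-1}$ of modulus one, apply Lemma~\ref{lem:wave} with error $2^{-j}\delta$ to
\[
F_j(x,\theta):=\operatorname{Re}\Big(r_jz_{j-1}\big(e^{\mathrm i\rho_j\sin\theta}-B(\rho_j)\big)\mathbf e_j\Big).
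\]
We obtain $\lambda_j$ and $w_j$, and we set $z_j:=z_{j-1}e^{\mathrm i\rho_j\sin(\lambda_j\psi_j)}$. Then
\[
F_j(x,\lambda_j\psi_j)=\operatorname{Re}\big((r_jz_j-r_{j-1}z_{j-1})\,\mathbf e_j\big).
\]
Near each point, $r_j=1$ and $z_j=z$ is independent of $j$ for large $j$. At most four of the terms are non-zero at any point, so replacing $\mathbf e_j$ by $\mathbf e$ changes their sum by $O(\delta)$. The sum then telescopes, and $\sigma:=\sum_jw_j=\operatorname{Re}(z\mathbf e)+O(\delta)$.

\medskip

\emph{The case $n\ge4$.} Let $\mu_1\ge\mu_2$ denote the two largest eigenvalues of a symmetric tensor. Fix an integer $N$ with $\sqrt{(n+1)/N}\le1/200$. We claim that for every smooth $\sigma$ with $|\sigma|\le1$ there is a smooth $w$ with $\cJ w=0$ and
\begin{equation}\label{eq:stage}
\begin{gathered}
\tr w=O(\delta),\qquad |\sigma+w|^2=|\sigma|^2+\tfrac1N+O(\delta),\\
\mu_1(\sigma+w)\le\max\{\mu_1(\sigma),\,0.73\}+O(\sqrt\delta).
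\end{gathered}
\end{equation}
The lemma follows by applying this $N$ times, starting from $\sigma=0$.

Every point lies in a ball carrying a function $\psi$ without critical points such that $\xi=d\psi/|d\psi|$ satisfies $\sigma(\xi,\xi)\ge\mu_1(\sigma)-\delta$ on the ball. Choose a locally finite family of compactly supported functions $\chi_j\ge0$ with $\sum_j\chi_j^2=1$, at most $n+1$ of which are non-zero at any point, such that $\supp\chi_j$ lies in such a ball $U_j$. Denote its phase and direction by $\psi_j$ and $\xi_j$.

Put $\sigma_0:=\sigma$, and suppose that $\sigma_{j-1}$ is defined. The bundle $\TT_{\xi_j}$ has rank $\frac12n(n-1)-1>n$. Hence the projection of $\sigma_{j-1}$ to this bundle is $\delta$-close to a nowhere vanishing section. The orthogonal complement of that section is trivial over $U_j$. We therefore find orthonormal sections $e_j,e_j'$ of $\TT_{\xi_j}$ whose inner products with $\sigma_{j-1}$ are at most $\delta$ in absolute value. Apply Lemma~\ref{lem:wave} with error $2^{-j}\delta$ to the Nash spiral
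\[
F_j(x,\theta):=N^{-1/2}\chi_j\,(e_j\cos\theta+e_j'\sin\theta),
\]
and put $\sigma_j:=\sigma_{j-1}+w_j$ and $w:=\sum_jw_j$. All partial sums of $w$ have norm at most $1/200+\delta$, and
\[
|\sigma_j|^2-|\sigma_{j-1}|^2=\tfrac1N\chi_j^2+O(\delta\chi_j)+O(2^{-j}\delta).
\]
This gives the first line of \eqref{eq:stage}.

For the second line, fix a point. If $\mu_1(\sigma)-\mu_2(\sigma)\le1/100$, then $\mu_2(\sigma)\le1/\sqrt2$ implies
\[
\mu_1(\sigma+w)\le\tfrac1{\sqrt2}+\tfrac1{100}+|w|\le0.73 .
\]
Otherwise, let $v$ be a unit eigenvector for $\mu_1(\sigma)$. Each $\xi_j$ defined at the point is $O(\sqrt\delta)$-close to $\pm v$, so $w(v,\cdot)=O(\sqrt\delta)$. On $v^\perp$ we have $\sigma+w\le(\mu_2(\sigma)+|w|)g\le\mu_1(\sigma)g$. Thus $\mu_1(\sigma+w)\le\mu_1(\sigma)+O(\sqrt\delta)$.
\end{proof}

The derivatives of $\sigma$ grow without control as $\eta\to0$. It is therefore essential that the threshold in the next lemma depends on the dimension only.

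\begin{lemma}\label{lem:exact}
There are constants $t_0,C_0>0$, depending only on $n$, with the following property. Let $0<t\le t_0$, and let $k_1$ and $f$ be smooth with
\[
\Pi(k_1)\ge\tfrac1{10}g,\qquad |k_1|\le2n,\qquad \tfrac12t^2\le Q(k_1)-f\le2t^2 .
\]
Then there is a smooth $k$ such that
\[
Q(k)=f,\qquad \cJ k=\cJ k_1,\qquad |k-k_1|\le C_0t,\qquad \Pi(k)\ge\tfrac1{20}g .
\]
If $M$ is closed, then moreover every smooth function has the form $Q(k,\ell)$ for a smooth $\ell$ with $\cJ\ell=0$.
\end{lemma}

\begin{proof}
Write $\Pi_1:=\Pi(k_1)$ and $Q(k_1)-f=t^2m$, so that $\frac12\le m\le2$. Put $\beta:=t^2$. Constants $C$ depend only on $n$.

\medskip

\emph{Choice of a scale.} Let $0<\delta\le\delta_0(n)$ be small. We call a smooth function $s\colon M\to(0,1]$ admissible if the following holds for every $x\in M$. The map $y\mapsto\exp_x(s(x)y)$ is a chart on $\{|y|<10\}$. In this chart, the functions $m$ and $s/s(x)$, and the components of $g$ and $k_1$ with respect to normal coordinates at $x$, differ from their values at $y=0$ by at most $\delta$ in $C^{10}$. There are admissible functions below any given positive continuous function: take a locally finite sum of bump functions with sufficiently small coefficients.

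For a tensor $T$, let $\|T\|_j$ be the supremum over $x$ of the $C^{j,\alpha}$-norms of these components of $T$, as functions of $y$ on $\{|y|\le1\}$. The operator
\[
Lu:=s^2\langle\Pi_1,\nabla^2u\rangle-u
\]
is uniformly elliptic with uniformly bounded coefficients in these charts. A bounded $C^2$-function satisfies $\sup|u|\le\sup|Lu|$. Indeed, if $u(x)>\sup u-\epsilon$, then $u-2\epsilon|y|^2$ has an interior maximum in $\{|y|\le1\}$, where $u\le\sup|Lu|+C\epsilon$. Solving Dirichlet problems on an exhaustion of $M$ and using the interior Schauder estimates, we see that $L$ is invertible with
\begin{equation}\label{eq:L}
\|L^{-1}F\|_2\le C\|F\|_0 .
\end{equation}

\medskip

\emph{The wave.} Choose a maximal family of points $x_j$ for which the balls of radius $s(x_j)/3$ are disjoint, and let $U_j$ be the ball of radius $s(x_j)$ about $x_j$. There are $\chi_j\in C_c^\infty(U_j)$ with $\sum_j\chi_j^2=1$ and $\|\chi_j\|_2\le C$. Each $U_j$ meets at most $C$ others. We can thus choose integers $1\le c_j\le C$ which are distinct for distinct intersecting balls.

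Put $\psi_j:=3^{c_j}y^1$ in the chart at $x_j$. Let $\omega$ be one of the functions $\psi_j$, $2\psi_j$ or $\psi_i\pm\psi_j$ with $i\neq j$. On its domain, the covector $\xi_\omega:=s\,d\omega$ satisfies $1\le|\xi_\omega|\le C$. Write $\xi_j:=\xi_{\psi_j}$. The Gram--Schmidt process gives a unit section $e_j$ of $\TT_{\xi_j}$ over $U_j$ with uniformly bounded derivatives in the charts. Define
\[
b_j:=-\frac{\langle\Pi_1,e_j\rangle}{\Pi_1(\xi_j,\xi_j)},\qquad \ell_j:=e_j+b_j\,\xi_j\otimes\xi_j,\qquad W_1:=\sqrt2\sum_j\chi_j\ell_j\cos(\psi_j/\beta).
\]
Then $Q(k_1,\ell_j)=0$ and $Q(\ell_j)=-1$. Expanding the products of cosines gives
\[
Q(W_1)=-1+\sum_\omega q_\omega\cos(\omega/\beta),
\]
where $q_\omega=-\chi_j^2$ for $\omega=2\psi_j$, and $q_\omega=2\chi_i\chi_jQ(\ell_i,\ell_j)$ for $\omega=\psi_i\pm\psi_j$ with $i<j$. We cancel these terms by
\[
W_2:=-\sum_\omega a_\omega\,\xi_\omega\otimes\xi_\omega\cos(\omega/\beta),\qquad a_\omega:=\frac{q_\omega}{2\Pi_1(\xi_\omega,\xi_\omega)} .
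\]
Thus
\begin{equation}\label{eq:algebra}
Q(k_1,W_1)=0,\qquad Q(W_1)+2Q(k_1,W_2)=-1 .
\end{equation}
All sums have at most $C$ non-zero terms in each chart. Each oscillating factor has $C^{0,\alpha}$-norm at most $C\beta^{-\alpha}=Ct^{-1/4}$, so $\|W_1\|_0+\|W_2\|_0\le Ct^{-1/4}$.

By \eqref{eq:symbol}, approximate potentials for $W_1$ and $W_2$ are given by
\[
H_1:=-\sqrt2\sum_j\chi_j\big(|\xi_j|^{-2}e_j+b_j\hat g\big)\cos(\psi_j/\beta),\qquad H_2:=\sum_\omega a_\omega\hat g\cos(\omega/\beta).
\]
More precisely, for every function $a$ and $l=1,2$ we have
\begin{equation}\label{eq:potentials}
\begin{split}
\|\cT(\beta^2s^2aH_l)-aW_l\|_0&\le Ct^{7/4}\|a\|_2,\\
\|\cT(s^2a\hat g)-s^2\nabla^2a\|_0&\le Ct^{7/4}\|a\|_2,
\end{split}
\end{equation}
provided that $\delta$ and $s$ are small enough. To see this, consider first $\cP$ in place of $\cT$. In the first line, the term with two derivatives on the cosine and none on $d\omega$ is $aW_l$. All other terms carry a factor $\beta$, and contribute at most $C\beta^{1-\alpha}\|a\|_2=Ct^{7/4}\|a\|_2$. In the second line, the difference is $\nabla^2(s^2a)-s^2\nabla^2a$, whose norm is at most $C\delta\|a\|_2$. Finally, the $C^1(V_i)$-norms of the two potentials are at most $C\|a\|_2\sup_{V_i}s$. By Lemma~\ref{lem:potential}, we can take $s$ so small that $\cK_i$ contributes at most $2^{-i}t^2\|a\|_2$ for every $i$. From now on, $\delta$ and $s$ are fixed.

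\medskip

\emph{The equation.} For a function $u$ with $\|u\|_2\le\frac14$, put $\phi:=\sqrt{m+u}$ and
\[
h(u):=s^2\big(\beta^2t\,\phi H_1+\beta^2t^2\phi^2H_2+\tfrac12t^2u\,\hat g\big),\qquad k(u):=k_1+\cT h(u).
\]
Then $\cJ k(u)=\cJ k_1$. We write
\[
k(u)=k_1+t(\phi W_1+V),\qquad V=t\phi^2W_2+\tfrac12ts^2\nabla^2u+E,
\]
which defines $V$ and $E$. The maps $u\mapsto\phi$ and $u\mapsto\phi^2$ are smooth, and they and their derivatives are bounded by $C$ with respect to $\|\cdot\|_2$. Hence \eqref{eq:potentials} gives
\[
\|E\|_0\le Ct^{7/4},\qquad \|V\|_0\le Ct^{3/4},
\]
and the same bounds hold for the derivatives of $E$ and $V$ with respect to $u$. Using \eqref{eq:algebra} and $m-\phi^2=-u$, we compute
\begin{align*}
t^{-2}\big(Q(k(u))-f\big)&=m+2t^{-1}Q(k_1,V)+Q(\phi W_1+V)\\
&=m-\phi^2+s^2\langle\Pi_1,\nabla^2u\rangle+\cE(u)\\
&=Lu+\cE(u),
\end{align*}
where
\[
\cE(u):=2t^{-1}Q(k_1,E)+2Q(\phi W_1,V)+Q(V).
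\]
The three terms have norms at most $Ct^{3/4}$, $Ct^{1/2}$ and $Ct^{3/2}$, and so do their derivatives with respect to $u$. By \eqref{eq:L}, the map $u\mapsto-L^{-1}\cE(u)$ is a contraction of the ball $\{\|u\|_2\le\frac14\}$ once $t\le t_0(n)$. For its fixed point $u$, the tensor $k:=k(u)$ satisfies $Q(k)=f$. Since $\sup|W_1|\le C$, we also have $|k-k_1|\le C_0t$, and hence $\Pi(k)\ge\frac1{20}g$ for small $t_0$.

\medskip

\emph{Regularity.} Regard $\cK h(u)$ as given. Then
\[
Q\big(k_1+\cP h(u)+\cK h(u)\big)=f
\]
is a fully nonlinear second order equation for $u$. The derivative of its left hand side with respect to $s^2\nabla^2u$, in the direction $\xi\otimes\xi$, equals
\[
2\Big\langle\Pi(k),\ \tfrac12t^2\xi\otimes\xi+\beta^2p(\xi)\big(\tfrac t{2\phi}H_1+t^2H_2\big)\Big\rangle=t^2\big(\Pi(k)(\xi,\xi)+O(t^3)|\xi|^2\big).
\]
The equation is therefore elliptic at $u$ for small $t_0$. If $u$ is of class $C^{j,\alpha}$ with $j\ge2$, then so is $\cK h(u)$ by Lemma~\ref{lem:potential}, and Schauder theory shows that $u$ is of class $C^{j+2,\alpha}$. Thus $u$ and $k$ are smooth.

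Finally, let $M$ be closed. The derivative of $u\mapsto Q(k(u))$ at the fixed point is $t^2(L+D\cE(u))$, which is invertible. By the same regularity argument, the preimage $\dot u$ of a smooth function is smooth. The tensor $\ell:=2\cT(Dh(u)\dot u)$ proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:constraints}]
Fix a small $t\in(0,t_0]$, put $b:=\sqrt{n(n-1)-t^2}$, and take $\sigma$ from Lemma~\ref{lem:approx}. Then
\begin{align*}
Q(g+b\sigma)&=n(n-1)+2(n-1)b\tr\sigma+b^2\big((\tr\sigma)^2-|\sigma|^2\big)=t^2+O(\eta),\\
\Pi(g+b\sigma)&=(n-1+b\tr\sigma)g-b\sigma\ge\Big(n-1-\tfrac34\sqrt{n(n-1)}-O(\eta)\Big)g .
\end{align*}
For $n\ge3$ we have $n-1-\frac34\sqrt{n(n-1)}>\frac17$ and $\sqrt n+\sqrt{n(n-1)}<2n$. Choose $\eta$ much smaller than $t^2$. Since $f$ and $k_0$ are bounded, for all large $c$ the tensor
\[
k_1:=g+b\sigma+c^{-1}k_0
\]
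and the function $c^{-2}f$ satisfy the assumptions of Lemma~\ref{lem:exact}. Let $k'$ be the resulting tensor, and put $k:=ck'$. Then $Q(k)=f$, $\cJ k=\cJ k_0$ and $\Pi(k)>0$. Moreover $|\tr k'-n|\le Ct$, which is at most $\varepsilon$ if $t$ was chosen small enough. This proves Theorem~\ref{thm:constraints}.

For $f=2\Lambda-\scal_g$ and $k_0=0$ we obtain a smooth solution of \eqref{eq:constraints}, and Theorem~\ref{thm:main} follows from \cite{CBG}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Let $\kappa\in\bbR$ and $f:=\scal_g-(n-1)\kappa$. By a theorem of Koiso \cite{Koiso}, see also \cite{AMM}, a real analytic solution of $Q(k)=f$, $\cJ k=0$ is the second fundamental form of $(M,g)$ in a Riemannian manifold $(M\times(-\epsilon,\epsilon),\overline g)$ with $\Ric_{\overline g}=\kappa\overline g$. It remains to make our solution analytic.

Let $k$ be the smooth solution constructed above. Let $\mathcal Y$ be the space of pairs consisting of a function and a $1$-form, both of class $C^{0,\alpha}$, where the $1$-form is orthogonal to the Killing fields. The image of $\cJ$ consists of all smooth $1$-forms with this property, by the Fredholm alternative for $Z\mapsto\dv\cL_Zg$. Together with the last assertion of Lemma~\ref{lem:exact}, this shows that every smooth element of $\mathcal Y$ lies in the image of
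\[
D\ell:=\big(2Q(k,\ell),\,\cJ\ell\big).
\]
For a function $v$ and a vector field $Z$, put $\ell(v,Z):=\nabla^2v+\Pi^{-1}(\cL_Zg)$. Then
\[
\cJ\ell(v,Z)=\Ric(\nabla v,\cdot)-\dv\cL_Zg .
\]
Thus $(v,Z)\mapsto D\ell(v,Z)$ is a second order system with block diagonal principal part $(2\langle\Pi(k),\nabla^2v\rangle,-\dv\cL_Zg)$, and it is elliptic. Its image in $\mathcal Y$, for $(v,Z)$ of class $C^{2,\alpha}$, has a finite dimensional complement of smooth elements. Since analytic tensors are dense in $C^\infty$, there are analytic tensors $\ell_1,\dots,\ell_r$ such that $D\ell_1,\dots,D\ell_r$ span a complement.

Let $\tilde k$ be an analytic tensor which is sufficiently $C^2$-close to $k$. By the implicit function theorem, there is a solution
\[
k'=\tilde k+\ell(v,Z)+\sum_ia_i\ell_i,\qquad a_i\in\bbR,
\]
of $Q(k')=f$, $\cJ k'=0$, with $a_i$ small and $(v,Z)$ small in $C^{2,\alpha}$. These equations form an analytic elliptic system for $(v,Z)$. By Morrey's theorem \cite{Morrey}, the pair $(v,Z)$ is analytic, and so is $k'$.
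\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We comment on the hypotheses and record some questions which the proof leaves open.

\begin{enumerate}[itemsep=.5em]
\item Theorem~\ref{thm:main} is false for $n=2$. A $3$-dimensional Ricci-flat spacetime is flat. A spacelike $2$-sphere in it would develop to a spacelike immersion into Minkowski space, and its projection to $\bbR^2$ would be a local diffeomorphism.

\item Theorem~\ref{thm:main} applies to asymptotically flat metrics of negative mass. This does not contradict the positive mass theorem, because $k$ does not decay at infinity. We do not determine which asymptotically flat metrics admit a \emph{decaying} vacuum second fundamental form. In particular, we do not know whether this holds for smoothings of the metrics in \cite{FHH}.

\item Without any curvature assumption, Theorem~\ref{thm:main} applies to each relatively compact open subset of a Riemannian manifold of dimension at least three. We do not know whether the bound on the scalar curvature is needed globally.

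\item The mean curvature in Theorem~\ref{thm:constraints} is constant up to an arbitrarily small relative error, but the correction $\nabla^2u$ changes it. Whether every closed Riemannian $3$-manifold occurs as a vacuum slice of exactly constant mean curvature is not decided here.
\end{enumerate}

\end{document}
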